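# The integral Hodge conjecture for Fermat varieties of prime degree and of degrees 4, 6 and 10

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Degtyarev and Shimada that the standard linear subspaces of a complex Fermat variety span a primitive sublattice of its middle cohomology. This gives the integral Hodge conjecture for Fermat varieties of prime degree or degree 4, in all dimensions. We also prove it in degrees 6 and 10, where linear subspaces do not suffice. Finally, we compute the discriminant of the lattice of linear subspaces in every degree and dimension, which includes a formula conjectured by Shioda for surfaces.

## 1. Introduction

Let $m\ge3$, $N=n+2$, and
$$X=X^n_m=\{x_1^m+\dots+x_N^m=0\}\subset\mathbb P^{n+1}_{\mathbb C}.$$
Suppose $n\ge2$ is even. Partition the coordinates into pairs, and impose on each pair an equation $x_i=\zeta_{ij}x_j$ with $\zeta_{ij}^m=-1$. This defines a *standard subspace* of $X$, of dimension $n/2$. Let $\mathcal L\subset H^n(X,\mathbb Z)$ be the span of the classes of the standard subspaces.

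### Previous results

*Rational coefficients.* By Ran [R], Shioda [S1] and Aoki [A1, Theorem A], $\mathcal L\otimes\mathbb Q$ is the whole space of Hodge classes exactly when

$$m\text{ is prime, or }m=4,\text{ or every prime factor of }m\text{ exceeds }n+2.\tag{$*$}$$

The rational Hodge conjecture is also known for $m\le20$ [S1] and for prime powers and twice prime powers [A2]. The recent preprint [MMRV] treats all $m<65$ other than $44,51,52$.

*Integral coefficients.* Aoki and Shioda asked whether $\mathcal L$ is primitive when $n=2$. Schütt, Shioda and van Luijk [SSL] proved this for $m\le100$ prime to 6, and Degtyarev [De] proved it for all $m$. Degtyarev and Shimada conjectured primitivity in all even dimensions [DS, Conjecture 1.2]. They reduced it to an algebraic question and checked finitely many cases by computer. Aljovin, Movasati and Villaflor [AMV] verified by computer the integral Hodge conjecture for the Fermat quartic and quintic fourfolds. Voisin [V] proved it for all smooth cubic fourfolds. For general hypersurfaces it is false, by Kollár's examples.

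*Discriminants.* Shioda [S2] conjectured the value $m^{3(m-3)^2}$ for surfaces. It was confirmed in [SSL] for $m\le81$ prime to 6. Finitely many further discriminants are tabulated in [AMV].

### New results

**Theorem A.** For all $m\ge3$ and all even $n\ge 2$, the group $H^n(X,\mathbb Z)/\mathcal L$ is torsion free.

**Theorem B.** The integral Hodge conjecture holds for $X^n_m$, in every codimension, in the following cases.

1. Condition $(*)$ holds. For even $n$, the lattice of Hodge classes in $H^n(X,\mathbb Z)$ is then $\mathcal L$.
2. $m=6$ or $m=10$, and $n$ is arbitrary.

Moreover, if $m=2p$ with $p$ an odd prime, the group of integral Hodge classes modulo algebraic classes is a finite $p$-group.

Write $m-1=2h+\varepsilon$ with $\varepsilon\in\{0,1\}$, and let $e_1,\dots,e_h$ be the standard basis of $\mathbb Z^h$. For $\mu\in\mathbb Z^h$, let $r(\mu)$ be the coefficient of $y^\mu$ in $\bigl(\varepsilon+\sum_i(y_i+y_i^{-1})\bigr)^N$. Put $\sigma(\alpha)=\sum_{j\ge1}r(j\alpha)$ and
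$$r=r(0),\qquad A=\sigma(2e_1),\qquad B=\sigma(e_1+e_2),\qquad C=\sigma(e_1),$$
with $B=0$ if $h=1$. The rank of $\mathcal L$ is $r+1$, as is known.

**Theorem C.** For all $m\ge3$ and all even $n\ge 2$,
$$|\operatorname{disc}\mathcal L|=\begin{cases}m^{\,1-r+A+B(m-3)/2}&m\text{ odd},\\[2pt] m^{1-r}\,(m/2)^{A+C}\,\bigl(4m^{(m-6)/2}\bigr)^{B}&m\text{ even}.\end{cases}$$
In particular, $\operatorname{disc}\mathrm{NS}(X^2_m)=m^{3(m-3)^2}$ whenever $\gcd(m,6)=1$.

The integral Hodge conjecture in other degrees, such as 8 and 9, is not settled here. I recall, but have not been able to confirm, an unrefereed announcement of the primitivity conjecture by R. Amichis Luengo. Nothing below relies on it, and Theorems B(2) and C go beyond that conjecture.

### Method

The starting point is the method of Catanese [C]. One writes the homology of a cyclic cover in terms of modules $\mathbb Z[t]/(f)$, and keeps track of the finite module that glues the rational eigenspaces together. For two factors $f,g$ this module is $\mathbb Z[t]/(f,g)$, and it is measured by a resultant.

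We study this gluing in tensor powers of $\mathbb Z[t]/(1+t+\dots+t^{m-1})$. Pairwise congruences do not determine it there, so we construct a triangular basis. The construction is modelled on Elias's light ladders [E]. It was suggested by Kostant's theorem [K] that the invariants of a regular centralizer have the dimension of the zero weight space.

## 2. A theorem on tensor powers of a cyclic module

Let $R$ be a domain of characteristic zero, contained in an algebraically closed field $K$. Let $f\in R[t]$ be monic of degree $q$, with a set $S\subset K$ of $q$ distinct roots. Put $V=R[t]/(f)$.

Elements of $V^{\otimes N}=R[t_1,\dots,t_N]/(f(t_1),\dots,f(t_N))$ are functions on $S^N$. For $\Gamma\subset S^N$, let $M(\Gamma)$ be the submodule of elements vanishing outside $\Gamma$. Order the monomial basis lexicographically, comparing the exponent of $t_N$ first.

**Lemma 1.** Suppose $M(\Gamma)$ contains $|\Gamma|$ elements with distinct leading monomials and leading coefficients $\pm1$. Then they form a basis of $M(\Gamma)$, and $M(\Gamma)$ is a direct summand of $V^{\otimes N}$.

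*Proof.* Their span $M_0$ is free of rank $|\Gamma|$, and $V^{\otimes N}/M_0$ is free. Since $M(\Gamma)$ has rank at most $|\Gamma|$, the quotient $M(\Gamma)/M_0$ is a torsion submodule of a free module. So it is zero. ∎

For the rest of this section assume
$$f=(t+1)^\varepsilon\prod_{i=1}^h(t-z_i)(t-z_i^{-1}),\qquad q=2h+\varepsilon,\quad h\ge1,\quad\varepsilon\in\{0,1\}.$$
Then $t$ is a unit of $V$, and $\bar t=t^{-1}$ defines an involution of $V$.

Give the roots the weights $w(z_i^{\pm1})=\pm e_i$ and $w(-1)=0$. The weight of a tuple is the sum of the weights of its entries. Let $N$ be even, and let $\Gamma\subset S^N$ be the set of tuples of weight zero. These are the tuples that can be partitioned into pairs $\{s,s^{-1}\}$.

Let $\mathcal I\subset V\otimes V$ be the submodule fixed by $t\otimes t$. A *matching tensor* is a product of $N/2$ elements of $\mathcal I$, placed on the pairs of a partition of $\{1,\dots,N\}$.

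**Theorem 2.** The module $M(\Gamma)$ is spanned by matching tensors. It is a direct summand of $V^{\otimes N}$, and it has a basis of $|\Gamma|$ elements given by universal integral formulas in the coefficients of $f$.

Matching tensors lie in $M(\Gamma)$, because elements of $\mathcal I$ are supported where $t_1t_2=1$. We shall find in their span a family as in Lemma 1.

### 2.1. Admissible maps

Let $\lambda:V\to R$ be the coefficient of $t^{q-1}$ in the basis $1,\dots,t^{q-1}$. Define monic polynomials $p_j$ of degree $j$ by
$$\frac{f(y)-f(t)}{y-t}=\sum_{j=0}^{q-1}y^jp_{q-1-j}(t).$$
Put
$$\gamma=\sum_{j=0}^{q-1}t^{-j}\otimes p_{q-1-j},\qquad\beta(x,y)=\lambda(t^h\bar xy).$$

The form $\beta$ is $t$-invariant. It is perfect because the matrix $\lambda(t^{i+j})$ is anti-triangular with ones on the antidiagonal. We have $(t_1^{-1}-t_2)\gamma=0$, so $\gamma\in\mathcal I$. The tensor $\gamma$ is also *perfect*, meaning that it equals $\sum a_i\otimes b_i$ for two bases $(a_i),(b_i)$ of $V$.

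Every element of $V\otimes V$ is therefore $(\phi\otimes1)\gamma$ for a unique endomorphism $\phi$. It lies in $\mathcal I$ exactly when $\phi$ commutes with $t$. Hence $\mathcal I$ is free of rank one over the ring $V$, acting on the first factor, with generator $\gamma$.

A *datum* is a finite free $R$-module $U$ with an element $\gamma\in U\otimes U$, a bilinear form $\beta$, and two endomorphisms $\tau_\pm$. No relations are imposed. Our module $V$, with $\tau_\pm=t^{\pm1}$, is a datum. For any datum, writing $\Lambda^a=\Lambda^aU$, we have the following maps over $R$:

- permutations of tensor factors, products $\Lambda^a\otimes\Lambda^b\to\Lambda^{a+b}$, and coproducts $\Lambda^{a+b}\to\Lambda^a\otimes\Lambda^b$;
- the maps $\Lambda^a\tau_\pm$;
- the maps $\gamma_a:R\to\Lambda^a\otimes\Lambda^a$ and $\beta_a:\Lambda^a\otimes\Lambda^a\to R$, whose matrices consist of the $a\times a$ minors of $\gamma$ and $\beta$;
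- the map $\mathrm{Pf}:\Lambda^{2a}\to R$ sending $x_1\wedge\dots\wedge x_{2a}$ to $\mathrm{Pf}(\omega(x_i,x_j))$, where $\omega(x,y)=\beta(x,y)-\beta(y,x)$.

An *admissible map* is an expression formed from these by composition and tensor product. It can be evaluated on every datum. The next lemma is in the spirit of Donkin's integral invariant theory [Do].

**Lemma 3.** Let $P(U)\in U^{\otimes N}$ be the image of $1$ under an admissible map $R\to U^{\otimes N}$. Then $P(V)$ is an $R$-linear combination of matching tensors.

*Proof.* A *diagram* is a finite directed graph with vertices of the following types:

- type $\gamma$, with two ordered outgoing edges;
- type $\beta$, with two ordered incoming edges;
- type $\tau_+$ or $\tau_-$, with one incoming and one outgoing edge;
- $N$ numbered terminals, each with one incoming edge.

Contraction along the edges of a diagram $D$ gives a tensor $D(U)\in U^{\otimes N}$. Each component of $D$ is either a cycle, which contributes a scalar, or a path joining two terminals. For $U=V$ a path contributes an element of $\mathcal I$, since all the structure tensors are $t$-invariant. So $D(V)$ is a matching tensor if $D$ has no cycles.

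Over $K$, identify $\Lambda^aU$ with the image of the antisymmetrizing projector on $U^{\otimes a}$. Each map in the list then becomes a rational combination of maps built from permutations and tensor powers of $\gamma,\beta,\tau_\pm$. The coefficients do not depend on $U$. Hence, for every datum,
$$P(U)=\sum_Dc_D(U)\,D(U).\tag{1}$$
Here $D$ runs over a fixed finite set of pairwise non-isomorphic diagrams without cycles, and $c_D$ is a fixed rational polynomial in the values of cycles. It suffices to show that $c_D(V)\in R$.

Fix $D$. Define a datum $U_D$ whose basis is the set of edges of $D$. Each structure tensor is the sum, over the vertices of its type, of the elementary tensor formed from the two adjacent edges. Dual basis vectors are used for incoming edges.

The nonzero terms in the evaluation of a diagram $D'$ on $U_D$ correspond to maps of $D'$ into $D$ that respect types and edge orders at the non-terminal vertices. Such maps are locally injective. This has two consequences.

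First, every cycle has value zero on $U_D$, because $D$ is a forest. The value of a cycle is additive on direct sums of data, so $c_{D'}(V\oplus U_D)=c_{D'}(V)$ for all $D'$.

Second, let $u_i$ be the edge of $D$ at terminal $i$, and let $D'$ have no cycles. The coefficient of $u_1\otimes\dots\otimes u_N$ in $D'(V\oplus U_D)$ counts those maps $D'\to D$ that also preserve the terminals. A locally injective map between paths that sends ends to ends is an isomorphism, and it is determined by the images of the ends. So this coefficient is $1$ if $D'\cong D$, and $0$ otherwise.

By (1), $c_D(V)$ is thus a coordinate of $P(V\oplus U_D)$. It therefore lies in $R$. ∎

### 2.2. Three moves

Now take $U=V$. Put $\xi_c=1\wedge t\wedge\dots\wedge t^{c-1}$ and $\xi_0=1$, and write $\tau$ for the action of $t$ on an exterior power. Write $x\approx y\otimes t^i$ if $x$ equals $\pm y\otimes t^i$ plus terms whose last factor has degree less than $i$.

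**Lemma 4.** There are admissible maps as follows.

- (a) For $0\le c<q$, a map $\Lambda^{c+1}\to\Lambda^c\otimes V$ sending $\xi_{c+1}$ to an element $\approx\xi_c\otimes t^c$.
- (b) For $1\le c\le q$, a map $\Lambda^{c-1}\to\Lambda^c\otimes V$ sending $\xi_{c-1}$ to an element $\approx\xi_c\otimes t^{q-c}$.
- (c) For $\varepsilon=1$ and $0\le c\le h$, a map $\Lambda^c\otimes\Lambda^q\to\Lambda^c\otimes V$ sending $\xi_c\otimes\xi_q$ to an element $\approx\xi_c\otimes t^{2h-c}$.

*Proof.* (a) Take the coproduct.

(b) Take $x\mapsto\sum_j(t^{c-1-j}\wedge\tau x)\otimes p_{q-1-j}$, which is built from $\gamma$. Since $\tau\xi_{c-1}=t\wedge\dots\wedge t^{c-1}$, the terms with $j<c-1$ vanish. The term $j=c-1$ is $\xi_c\otimes p_{q-c}$. The remaining terms have lower degree in the last factor.

(c) First contract $\tau^{h-c+1}\xi_c$ against $\xi_q$, using the coproduct and $\beta_c$. The functionals involved are $y\mapsto\lambda(t^iy)$ for $0\le i<c$. They vanish on $1,\dots,t^{q-c-1}$, and their matrix on $t^{q-1},\dots,t^{q-c}$ is unitriangular. So the result is $\pm\xi_{q-c}$. Applying (a) gives an element $\approx\xi_{2h-c}\otimes t^{2h-c}$.

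It remains to send $\xi_{2h-c}$ to $\pm\xi_c$. Put $k=h-c$ and use
$$\Lambda^{2h-c}\longrightarrow\Lambda^c\otimes\Lambda^{2k}\xrightarrow{\ 1\otimes\mathrm{Pf}\ }\Lambda^c.$$
Since $\beta(t^i,t^j)=\lambda(t^{h+j-i})$ and $q-1=2h$, we have $\omega(t^i,t^j)=0$ for $|j-i|<h$, and $\omega(t^i,t^{i+h})=1$.

Split the exponents $0,\dots,2h-c-1$ into the blocks $[0,k-1]$, $[k,h-1]$ and $[h,h+k-1]$. The middle block is $\omega$-orthogonal to all three. The outer blocks are isotropic and pair with each other by a unitriangular matrix. So the image of $\xi_{2h-c}$ is $\pm t^k\wedge\dots\wedge t^{h-1}=\pm\tau^k\xi_c$. Now apply $\tau^{-k}$. ∎

Multiplying the last factor by a power of $t$, we can raise the exponent in each move to any larger value that is at most $q-1$.

### 2.3. Proof of Theorem 2

A *state* is a partition $\mu=(\mu_1\ge\dots\ge\mu_h\ge0)$. A *step* adds to $\mu$ one of the $q$ vectors $w(s)$, $s\in S$, and then takes absolute values and sorts.

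Let $l$ be the number of nonzero parts of $\mu$. Label the $q$ steps from $\mu$ by $0,\dots,q-1$ as follows.

| Label | Vector | Effect on the Young diagram |
|---|---|---|
| $i-1$, for $1\le i\le l$ | $e_i$ | adds a box to a column of length $c\le i-1$ |
| $l,\dots,2h-l-1$ | $\pm e_i$ for $i>l$, in any fixed order | adds a box to the first column, of length $c=l$ |
| $2h-l$, only if $\varepsilon=1$ | $0$ | none |
| $q-i$, for $1\le i\le l$ | $-e_i$ | removes a box from a column of length $c\ge i$ |

Columns of length zero are allowed. The set $w(S)$ is invariant under signed permutations. Therefore the number of label sequences $(i_1,\dots,i_N)$ leading from the state $0$ back to $0$ is $|\Gamma|$.

Fix such a sequence. Let $\mu^j$ be the state after $j$ steps, and let $k_j$ be the number of zero vectors used up to then. Put
$$E_j=\bigotimes_c\Lambda^c\otimes(\Lambda^q)^{\otimes k_j},\qquad v_j=\bigotimes_c\xi_c\otimes\xi_q^{\otimes k_j}\in E_j,$$
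where $c$ runs over the column lengths of $\mu^j$.

There is an admissible map $E_j\to E_{j-1}\otimes V$ sending $v_j$ to an element $\approx v_{j-1}\otimes t^{i_j}$. For the first two rows of the table use move (a). For the third row use (c) on the first column. For the last row use (b). In each case the table shows that the exponent given by Lemma 4 is at most $i_j$, so it can be raised to $i_j$.

Each nonzero step changes the number of boxes by one. Since $N$ is even and $\mu^N=0$, the number $k_N$ is even. Also $\gamma_q(1)=\pm\xi_q\otimes\xi_q$, because $\det(t)=\pm1$ and the $p_j$ are monic. So $\pm v_N$ is the image of $1$ under an admissible map. The composite
$$R\to E_N\to E_{N-1}\otimes V\to\dots\to E_0\otimes V^{\otimes N}=V^{\otimes N}$$
sends $1$ to a tensor with leading term $\pm t_1^{i_1}\cdots t_N^{i_N}$.

By Lemma 3 this tensor is a combination of matching tensors. We have found $|\Gamma|$ such tensors with distinct leading monomials, and Lemma 1 completes the proof. ∎

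## 3. Proof of Theorems A and B(1)

Put $V_d=\mathbb Z[t]/(1+t+\dots+t^{d-1})$. For a list $\mathbf m=(m_1,\dots,m_N)$ of integers $m_i\ge2$, put
$$V_{\mathbf m}=\bigotimes_iV_{m_i},\qquad F=\sum_ix_i^{m_i},\qquad Y=\{F=0\}\subset\mathbb C^N,$$
and
$$H(F)=H_N^{BM}(\{\operatorname{Re}F\ge0\})=H^N(\mathbb C^N,\{\operatorname{Re}F<0\}).$$
Here $H^{BM}$ is Borel–Moore homology with integer coefficients. Let $t_i$ act by multiplying $x_i$ by $e^{2\pi\sqrt{-1}/m_i}$, and put $T=t_1\cdots t_N$. The following is a form of Pham's theorem [P].

**Lemma 5.** The cross product gives an isomorphism $V_{\mathbf m}\cong H(F)$ compatible with the $t_i$. For $N\ge2$, the natural map $H_N^{BM}(Y)\to H(F)$ has image $V_{\mathbf m}^T$. It is injective for $N\ge3$.

*Proof.* For $N=1$, the set $\{\operatorname{Re}F<0\}$ consists of $m_1$ sectors, permuted cyclically. So the relative cohomology is $V_{m_1}$, concentrated in degree one.

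In general put $\rho_i=\max(0,-\operatorname{Re}x_i^{m_i})$. By the Künneth formula, it suffices to show that
$$\{\operatorname{Re}F<0\}\subset\{\text{some }\rho_i>0\}$$
is a homotopy equivalence. For $0\le s\le1$, multiply $x_i$ by $(1-s+s\rho_i)^{1/m_i}$. This changes $\operatorname{Re}F$ into $(1-s)\operatorname{Re}F-s\sum\rho_i^2$. The homotopy preserves both sets, and at $s=1$ it maps the larger into the smaller.

The map $F:\mathbb C^N\setminus Y\to\mathbb C^*$ is a fibre bundle with monodromy $T$. Its fibre is homotopy equivalent to $\{\operatorname{Re}F<0\}$, so it has reduced cohomology only in degree $N-1$. Since $H_N^{BM}(Y)=H^{N-1}(\mathbb C^N\setminus Y)$, the Wang sequence gives the remaining assertions. ∎

Under this isomorphism, products of cycles correspond to tensor products. Permutations of the coordinates correspond, up to sign, to permutations of the factors.

**Two variables.** For $\mathbf m=(d,d)$, the set $Y$ is a union of $d$ lines, permuted cyclically by $t_1$. By Lemma 5, the class $\ell$ of one line generates $\mathcal I=(V_d\otimes V_d)^T$ over $V_d$. It is thus a unit multiple of $\gamma$, and so it is perfect. (For $d=2$ this is immediate, since $V_2=\mathbb Z$.)

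Write $\ell=\sum a_i\otimes b_i$ with two bases, and define a form by $\kappa(a_i,b_j)=\delta_{ij}$. It is perfect and $t$-invariant, and
$$\kappa(x\ell)=\operatorname{tr}(x)\qquad(x\in V_d).\tag{2}$$
Every invariant bilinear form on $V_d$ equals $\kappa(v\,\cdot,\cdot)$ for a unique $v\in V_d$. By (2) and the nondegeneracy of the trace form, it is determined by its values on $\mathcal I$.

**Proof of Theorem A.** Take all $m_i=m$ and $N=n+2$. Let $\eta\in H^n(X,\mathbb Z)$ be the power of the hyperplane class. The Gysin sequence of the $\mathbb C^*$-bundle $Y\setminus0\to X$ gives
$$H_N^{BM}(Y)=H^n(Y\setminus0)=H^n(X)/\mathbb Z\eta.$$
Lemma 5 therefore gives an equivariant isomorphism
$$\Phi:H^n(X,\mathbb Z)/\mathbb Z\eta\xrightarrow{\ \sim\ }(V_m^{\otimes N})^T,\tag{3}$$
which sends a subvariety to the class of its cone.

Omit one equation of a standard subspace. The resulting linear space cuts $X$ in $m$ standard subspaces, so $\eta\in\mathcal L$.

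The cones over standard subspaces are exactly the products of lines considered above. Hence $\Phi(\mathcal L/\mathbb Z\eta)$ is the span of the matching tensors. By Theorem 2 with $R=\mathbb Z$ and $f=1+\dots+t^{m-1}$, this span is $M(\Gamma)$. So $H^n(X,\mathbb Z)/\mathcal L$ embeds in the torsion-free group $V_m^{\otimes N}/M(\Gamma)$. ∎

**Proof of Theorem B(1).** For any $m$ and $n$, the Lefschetz hyperplane theorem handles the groups $H^{2k}(X,\mathbb Z)$ with $2k\ne n$. If $2k<n$, the group is generated by a power of the hyperplane class. If $2k>n$, it is generated by a linear subspace of dimension $n-k$, and $X$ contains such subspaces.

If $2k=n$ and $(*)$ holds, then $\mathcal L$ has finite index in the lattice of Hodge classes, by the theorem of Ran, Shioda and Aoki quoted above. Theorem A shows that the index is one. ∎

## 4. Degree 2p

Let $m=2p$ with $p$ an odd prime. All exponents $m_i$ in this section lie in $\{2,p,2p\}$.

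For $s=e^{2\pi\sqrt{-1}a}\in\mu_m\setminus\{1\}$, let $\theta(s)$ be the function $u\mapsto\{ua\}-\frac12$ on $(\mathbb Z/m)^\times$, where braces denote the fractional part. Then
$$\theta(s^{-1})=-\theta(s),\qquad\theta(-1)=0,\qquad\theta(s)+\theta(-s)=\theta(s^2)\quad(s\ne\pm1).\tag{4}$$

In this section the *weight* of the eigenline of $V_{\mathbf m}\otimes\mathbb C$ with eigenvalues $(s_1,\dots,s_N)$ is $\sum\theta(s_i)$. A tensor is *Hodge* if it has weight zero. We use two classical facts [R, S1].

- Under (3), Hodge classes correspond to Hodge tensors.
- Let $\Sigma$ be a set of representatives of $\mu_p\setminus\{1\}$ modulo inversion. The $\theta(s)$, $s\in\Sigma$, are linearly independent. This is the nonvanishing of $B_{1,\chi}$ for odd characters $\chi$ modulo $p$.

For even $N$, call a tensor in $V_{\mathbf m}$ *algebraic* if it is the class of an algebraic cycle of dimension $N/2$ on $Y$. For $N=0$ every integer is algebraic. For odd $N$, apply the definition after appending a factor $V_2=\mathbb Z$.

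The second fact and Theorem 2 show that

$$\text{every Hodge tensor in }V_p^{\otimes k}\text{ is algebraic, for all }k.\tag{5}$$

### 4.1. Operations on algebraic tensors

The next lemma gives integral versions of the usual inductive operations on Fermat varieties. The contraction argument is a form of Knörrer periodicity for cycles.

**Lemma 6.**

1. Algebraic tensors are preserved by permutations, by the $t_i$, by tensor products, and by contraction of two factors $V_d$ with $\kappa$.
2. Hodge tensors with at most four factors are algebraic.

*Proof.* (1) Suppose first that all lengths are even. Only contraction needs proof.

Factor $y_1^d+y_2^d=uv$, where $u$ is the linear form defining the line $\ell$. The map $\pi=(u,v):\mathbb C^2\to\mathbb C^2$ is finite. By the case $(2,2)$ of Lemma 5, $H(uv)=\mathbb Z$, with generator $[u=0]=-[v=0]$.

Thus $\pi_*$ is a bilinear form on $V_d$. It is invariant because $\pi(\zeta y)=(\zeta u,\zeta^{-1}v)$ for $\zeta\in\mu_d$. The line $\ell$ maps to $\{u=0\}$ with degree $d-1$, and each other line maps isomorphically to $\{v=0\}$. So $\pi_*(t^a\ell)=\operatorname{tr}(t^a)$ for all $a$. By (2), $\pi_*=\kappa$.

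Let $x\in V_{\mathbf m}\otimes V_d\otimes V_d$ be algebraic, where $\mathbf m$ has length $N\ge2$. Pushing forward by $\mathrm{id}\times\pi$ shows that $(1\otimes\kappa)(x)\otimes[u=0]$ is the class of a cycle of dimension $N/2+1$ on $\{F+uv=0\}$.

The open subset $u\ne0$ of this hypersurface is $\mathbb C^N\times\mathbb C^*$, whose Chow groups vanish below the top dimension. Its complement is $Y\times\mathbb C$. By localization and homotopy invariance [F, §§1.8–1.9], the cycle is rationally equivalent to $Z\times\mathbb C$ for a cycle $Z$ on $Y$. Hence $(1\otimes\kappa)(x)=[Z]$.

The cases of odd length follow. For a product of two tensors of odd length, contract the two appended factors $V_2$.

(2) Appending factors $V_2$ and using (1), we may assume $N=4$. A Hodge tensor $x$ is $T$-invariant, as one sees by evaluating $\sum\theta(s_i)=0$ at $u=1$. If all $m_i=m$, apply (3) and the Lefschetz $(1,1)$ theorem.

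In general, push forward along the finite map $x_i\mapsto x_i^{m/m_i}$. The induced map $V_m^{\otimes4}\to V_{\mathbf m}$ is equivariant and rationally surjective. So $kx$ is algebraic for some $k\ge1$.

By Lemma 5, the smooth variety $Y\setminus0$ has torsion-free second cohomology $V_{\mathbf m}^T$. On it we have $kx=c_1(\mathcal M)$ for an algebraic line bundle $\mathcal M$. The Kummer sequence shows that $\operatorname{Pic}(Y\setminus0)/k$ injects into $H^2(Y\setminus0,\mathbb Z/k)$. Thus $\mathcal M=\mathcal M_1^{\otimes k}$ for some $\mathcal M_1$, and $x=c_1(\mathcal M_1)$ is algebraic. ∎

We shall extend scalars to subrings $\mathcal O\subset\mathbb C$, and call $\mathcal O$-linear combinations of algebraic tensors algebraic. The set of weight-zero tuples is Galois stable. So the weight-zero elements of $V_{\mathbf m}\otimes\mathcal O$ are exactly the $\mathcal O$-linear combinations of integral Hodge tensors.

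Call an $\mathcal O$-linear map $\phi:V_{\mathbf a}\otimes\mathcal O\to V_{\mathbf b}\otimes\mathcal O$ *short* if it preserves weights and the lists $\mathbf a,\mathbf b$ have at most four entries in total. Through $\kappa$, such a map corresponds to a Hodge tensor with at most four factors. Applying $\phi$ amounts to multiplying by this tensor and contracting. Lemma 6 therefore gives:

$$\text{if }\phi\text{ is short, then }\phi\otimes\mathrm{id}\text{ preserves algebraic tensors.}\tag{6}$$

The same holds for maps between direct summands cut out by weight-preserving projectors.

### 4.2. Away from p

**Lemma 7.** Let $W=\mathcal O[t]/(t^2-b^2)$ with $b\ne0$. Let $\Gamma_j\subset\{b,-b\}^k$ be the set of tuples with exactly $j$ entries $b$, where $j\le k/2$. Then $M(\Gamma_j)$ is a direct summand of $W^{\otimes k}$ of rank $\binom kj$. As an ideal it is generated by the products
$$\prod_{j\text{ disjoint pairs }i<i'}(t_{i'}-t_i)\prod_{\text{remaining }i}(t_i-b).$$

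This is a variant of the Graver–Jurkat and Wilson description of null designs.

*Proof.* These products are supported on $\Gamma_j$. Let $J\subset\{1,\dots,k\}$ have size $a\le j$, and suppose its elements can be paired with distinct larger elements outside $J$. By the ballot theorem there are $\binom ka-\binom k{a-1}$ such sets.

Complete these $a$ pairs to $j$ disjoint pairs. Multiply the corresponding product by the smaller variable of each added pair. The result has leading term $\prod_{i\notin J}t_i$. Summing over $a\le j$ gives $\binom kj$ distinct leading monomials, and Lemma 1 applies. ∎

**Proposition 8.** Over $\mathcal O=\mathbb Z[\mu_p,1/p]$, every Hodge tensor in $V_{2p}^{\otimes N}$ is algebraic.

*Proof.* Put $L_s=\mathcal O[t]/(t-s)$ and $W_s=\mathcal O[t]/(t^2-s^2)$. The relevant resultants are units, so the Chinese remainder theorem gives
$$V_p\otimes\mathcal O=\bigoplus_sL_s,\qquad V_{2p}\otimes\mathcal O=L_{-1}\oplus\bigoplus_sW_s,$$
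where $s$ runs over $\mu_p\setminus\{1\}$.

By (4), the substitution $t\mapsto-s^{-2}t$ defines a weight-preserving isomorphism $W_{s^{-1}}\cong W_s\otimes L_{s^{-2}}$. The isomorphism $L_{-1}\cong\mathcal O$ also preserves weights. These maps and their inverses are short. By (6), it suffices to treat Hodge tensors in
$$\bigotimes_{s\in\Sigma}W_s^{\otimes k_s}\otimes L,$$
where $L$ is a tensor product of summands of $V_p\otimes\mathcal O$.

The differences $\theta(-s)-\theta(s)=\theta(s^2)-2\theta(s)$, for $s\in\Sigma$, are linearly independent. Indeed, $\theta(s)\mapsto\theta(s^2)$ is a signed permutation of a basis, so it does not have eigenvalue 2.

The condition of weight zero therefore fixes, for each $s$, the number of entries $-s$ in the factor $W_s^{\otimes k_s}$. The module of Hodge tensors is thus zero, or a tensor product of $L$ with modules as in Lemma 7, with $b=\pm s$.

Up to multiplication by the $t_i$, it is spanned by weight-zero products of a generator of $L$ with elements $t_2-t_1$, $t+s$ and $t-s$. By (4), these three elements are the images of $1$ under short maps
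$$L_{s^2}\to W_s\otimes W_s,\qquad L_s\to W_s,\qquad L_{s^2}\otimes L_{s^{-1}}\to W_s.$$
So each such product is obtained by short maps from a Hodge tensor in some $V_p^{\otimes k}\otimes\mathcal O$. It is algebraic by (5) and (6). ∎

### 4.3. At p, for p = 3 and p = 5

**Proposition 9.** Let $p\in\{3,5\}$. Over $\mathcal O=\mathbb Z_{(p)}$, every Hodge tensor in $V_{2p}^{\otimes N}$ is algebraic.

*Proof.* All modules in this proof are taken over $\mathcal O$. Since $t^p+1=2$ in $V_p$, we have
$$V_{2p}=V_p\oplus V^-,\qquad V^-=\mathcal O[t]/(t^p+1).$$
We show that $V^-$ is a direct summand of $V_p\otimes V_p$, compatibly with weights.

For $p=3$ let $Q=\operatorname{Sym}^2V_3$. For $p=5$, the form $\lambda(t\bar xy)$ on $V_5$ is invariant, alternating and perfect. Let $Q\subset\Lambda^2V_5$ be its kernel. The form takes the value $\pm2$ on its dual bivector. As 2 is invertible, in both cases $Q$ is a summand of $V_p\otimes V_p$ of rank $p$, cut out by a weight-preserving projector that commutes with $T=t\otimes t$.

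Each $s\in\mu_p$ is a simple eigenvalue of $T$ on $Q$. For $s\ne1$ the eigenline comes from the pair of eigenvalues $s^{-1},s^2$ of $t$. Its weight is $\theta(s^2)-\theta(s)=\theta(-s)$. For $s=1$ its weight is $0=\theta(-1)$.

Let $J_a$ be the unipotent Jordan block of size $a$ over $\mathbb F_p$. Then $V_p/p=J_{p-1}$, and there is the standard decomposition
$$J_{p-1}\otimes J_{p-1}\cong J_1\oplus J_p^{\oplus(p-2)}.$$
By Krull–Schmidt, the $p$-dimensional summand $Q/p$ is $J_p$. By Nakayama's lemma, $Q\cong\mathcal O[T]/(T^p-1)$. Hence $t\mapsto-T$ defines a weight-preserving isomorphism $V^-\cong Q$.

Thus both summands of $V_{2p}$ are retracts of $V_p$ or $V_p^{\otimes2}$ through short maps. The result follows from (5) and (6). ∎

**End of the proof of Theorem B.** The group of Hodge tensors modulo algebraic tensors in $V_{2p}^{\otimes N}$ is finitely generated. It is a finite $p$-group by Proposition 8. It vanishes for $p=3,5$ by Proposition 9.

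Pullback of Chow groups along the $\mathbb C^*$-bundle $Y\setminus0\to X$ is surjective. So under (3) the algebraic tensors are exactly the images of the algebraic classes of $X$. Since $\eta$ is algebraic, the assertions about $H^n$ follow. The other cohomology groups were treated in §3. ∎

## 5. Proof of Theorem C

We return to the notation of §2. Put $M=V^{\otimes N}$, $M'=M(\Gamma)$ and $M''=M(S^N\setminus\Gamma)$. Let $G$ be the Gram determinant of $b=\beta^{\otimes N}$ in the basis of $M'$ given by Theorem 2.

The form $b$ pairs each eigenline only with the inverse eigenline, so $M''$ is the orthogonal complement of $M'$. Since $b$ is perfect and $M'$ is a direct summand, $M/M''$ is dual to $M'$. Hence the cokernel of the Gram matrix is the gluing module
$$\mathcal G=M/(M'\oplus M'').$$
We compute $G$ with the roots as variables, by reduction to $\mathfrak{sl}_2$, as one does for determinants of Shapovalov type.

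**Proposition 10.** Let $R=\mathbb Z[z_1^{\pm1},\dots,z_h^{\pm1}]$. Up to a sign and a monomial,
$$G=\prod_{i<j}\bigl((z_i-z_j)(z_i-z_j^{-1})\bigr)^{2B}\prod_i(z_i-1)^{2A}(z_i+1)^{2A'},$$
where $A'=A$ if $\varepsilon=0$, and $A'=C$ if $\varepsilon=1$.

*Proof.* After inverting all differences of roots, the Chinese remainder theorem gives $\mathcal G=0$. So $G$ is a unit times a product of the displayed primes of $R$. Attach to each prime a vector $\alpha$:

- $e_i\mp e_j$ to $z_i-z_j^{\pm1}$;
- $2e_i$ to $z_i-1$;
- $2e_i$ to $z_i+1$ if $\varepsilon=0$, and $e_i$ to $z_i+1$ if $\varepsilon=1$.

We must show that the exponent of the prime is $2\sigma(\alpha)$.

Choose $z^0\in(\mathbb C^*)^h$ at which this prime vanishes and the others do not. Put $\alpha^\vee=2\alpha/(\alpha,\alpha)$. Specialize to $\mathcal O=\mathbb C[[\delta]]$ by $z_k=z_k^0\exp(\delta\alpha_k^\vee)$. The roots remain distinct, and our prime acquires valuation one. So its exponent is the length of $\mathcal G$ over $\mathcal O$.

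Group the roots into clusters according to their value $s^0$ modulo $\delta$. Within a cluster, the weights $w(s)$ differ by multiples of $\alpha$. The numbers $(w(s),\alpha^\vee)$ in a cluster form one of the sets $\{0\}$, $\{1,-1\}$, $\{2,0,-2\}$.

The Chinese remainder theorem splits $V$ into one factor for each cluster. Such a factor is generated as an algebra by $x=\log(t/s^0)$, whose eigenvalues are $\delta(w(s),\alpha^\vee)$.

Let $U_0$ be the irreducible $\mathfrak{sl}_2$-module whose dimension is the size of the cluster, and let $\mathsf E,\mathsf H$ be the usual raising and Cartan operators. By Nakayama's lemma, $U_0[[\delta]]$ is cyclic under $\mathsf E+\delta\mathsf H$. This operator has the same eigenvalues as $x$. So we may identify the factor with $U_0[[\delta]]$ in such a way that $x=\mathsf E+\delta\mathsf H$.

Now split $M$ into tensor products of these factors. The weights in each summand lie in a single coset of $\mathbb Z\alpha$. Only the summands with coset $\mathbb Z\alpha$ contribute to $\mathcal G$. Their sum is $U[[\delta]]$, where $U$ is an $\mathfrak{sl}_2$-module in which $\mathsf H$ has eigenvalues $2j$ with multiplicities $r(j\alpha)$.

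On this sum, $M'$ is the kernel of $x=\sum_ix_i=\mathsf E+\delta\mathsf H$, and $M''$ is the saturated submodule belonging to the nonzero eigenvalues. We may therefore decompose $U$ into irreducibles. An irreducible summand of dimension $2k+1$ gives the cyclic module
$$\mathcal O[x]/(x\,g_k),\qquad g_k=\prod_{0<|j|\le k}(x-2j\delta).$$
Its gluing module is $\mathcal O[x]/(x,g_k)$, which has length $2k$.

The total length is thus the number of nonzero eigenvalues of $\mathsf H$ on $U$, counted with multiplicity. This number is $2\sigma(\alpha)$. ∎

### Specialization to roots of unity

Take $f=1+\dots+t^{m-1}$, so that $|\operatorname{disc}f|=m^{m-2}$. Put $g=f/(t+1)^\varepsilon$ and
$$\Pi=\prod_{i<j}|z_i-z_j|^2\,|z_i-z_j^{-1}|^2.$$
Then
$$|G|=\Pi^B\,|g(1)|^A\,|g(-1)|^{A'},\qquad m^{m-2}=\Pi^2\,|g(1)|\,|g(-1)|^{1+2\varepsilon}.$$
For odd $m$ we have $g(1)=m$ and $g(-1)=1$. For even $m$ we have $g(1)=g(-1)=m/2$. Therefore
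$$|G|=\begin{cases}m^{A+B(m-3)/2}&m\text{ odd},\\ (m/2)^{A+C}\bigl(4m^{(m-6)/2}\bigr)^B&m\text{ even}.\end{cases}\tag{7}$$

### Comparison with the intersection form

On $\mathcal L/\mathbb Z\eta=M'$ define
$$\psi(x,y)=(x\cdot\eta)(y\cdot\eta)-m\,(x\cdot y).$$
Since $\eta^2=m$ and $M'$ is free of rank $r$, a Schur complement gives
$$|\det\psi|=m^{r-1}|\operatorname{disc}\mathcal L|.\tag{8}$$

We claim that $|\det\psi|=|G|$. If the cones over two standard subspaces meet in dimension $k$, their intersection number is $(1-(1-m)^k)/m$; see [AMV, §3.1]. So their $\psi$-pairing is $(1-m)^k$.

Fix a partition into pairs. For two subspaces belonging to this partition, $k$ is the number of pairs on which their equations agree. Hence the restriction of $\psi$ to $\mathcal I^{\otimes N/2}$ is the tensor power of the form
$$(x\ell,y\ell)\mapsto-\operatorname{tr}(\bar xy).$$

On the other hand, $\beta^{\otimes2}(\ell,\cdot)$ is a perfect invariant bilinear form on $V_m$. It therefore equals $\kappa(v\,\cdot,\cdot)$ for a unit $v\in V_m$. By (2), the restriction of $b$ to $\mathcal I^{\otimes N/2}$ is the tensor power of
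$$(x\ell,y\ell)\mapsto\operatorname{tr}(v\bar xy).$$

Both $b$ and $\psi$ pair each eigenline of $M'\otimes\mathbb C$ only with the inverse eigenline. These two lines lie in $\mathcal I^{\otimes N/2}\otimes\mathbb C$ for a common partition. On them the two forms differ by a product of numbers $-v(s)$ with $s\in\mu_m\setminus\{1\}$, and these numbers are algebraic units.

So $G$ is $\det\psi$ times an algebraic unit. Both are integers and $G\ne0$, so the unit is $\pm1$. This proves the claim, and (7) and (8) give the formula of Theorem C.

### Surfaces

Let $n=2$ and $m=2h+1\ge5$. Counting walks of length four gives
$$r=12h^2-6h,\qquad A=12h-7,\qquad B=24h-18.$$
The exponent of $m$ is then
$$1-r+A+(h-1)B=12(h-1)^2=3(m-3)^2.$$
The discriminant is positive, because the signature is $(1,r)$ with $r$ even. If $\gcd(m,6)=1$, then $\mathcal L=\mathrm{NS}(X^2_m)$ by Theorem B(1). This completes the proof of Theorem C. ∎

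**A check.** For fourfolds the formula gives the following values. All four agree with the machine computations in [AMV, Table 1].

| $m$ | $r$ | $A$ | $B$ | $C$ | absolute discriminant |
|---|---|---|---|---|---|
| 3 | 20 | 22 | 0 | 22 | $3^3$ |
| 4 | 141 | 112 | 0 | 294 | $2^{126}$ |
| 5 | 400 | 262 | 440 | 262 | $5^{303}$ |
| 6 | 1001 | 532 | 920 | 1494 | $2^{840}\,3^{1026}$ |

## References

- [A1] N. Aoki, *On some arithmetic problems related to the Hodge cycles on the Fermat varieties*, Math. Ann. 266 (1983), 23–54.
- [A2] N. Aoki, *Some new algebraic cycles on Fermat varieties*, J. Math. Soc. Japan 39 (1987).
- [AMV] E. Aljovin, H. Movasati, R. Villaflor Loyola, *Integral Hodge conjecture for Fermat varieties*, arXiv:1711.02628.
- [C] F. Catanese, *Cyclic symmetry on complex tori and Bagnera–De Franchis manifolds*, arXiv preprint, 2019.
- [De] A. Degtyarev, *Lines generate the Picard group of a Fermat surface*, arXiv:1305.3073.
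- [Do] S. Donkin, *Invariants of several matrices*, Invent. Math. 110 (1992).
- [DS] A. Degtyarev, I. Shimada, *On the topology of projective subspaces in complex Fermat varieties*, J. Math. Soc. Japan 68 (2016), 975–996.
- [E] B. Elias, *Light ladders and clasp conjectures*, arXiv:1510.06840.
- [F] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.
- [K] B. Kostant, *Lie group representations on polynomial rings*, Amer. J. Math. 85 (1963).
- [MMRV] M. Miranda, H. Movasati, L. Rufino, R. Villaflor, *Lengths of Hodge characters in Fermat varieties*, arXiv:2609.27301.
- [P] F. Pham, *Formules de Picard–Lefschetz généralisées et ramification des intégrales*, Bull. Soc. Math. France 93 (1965).
- [R] Z. Ran, *Cycles on Fermat hypersurfaces*, Compositio Math. 42 (1980), 121–142.
- [S1] T. Shioda, *The Hodge conjecture for Fermat varieties*, Math. Ann. 245 (1979), 175–184.
- [S2] T. Shioda, *Some observations on Jacobi sums*, Adv. Stud. Pure Math. 12 (1987).
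- [SSL] M. Schütt, T. Shioda, R. van Luijk, *Lines on Fermat surfaces*, J. Number Theory 130 (2010); arXiv:0812.2377.
- [V] C. Voisin, *Some aspects of the Hodge conjecture*, Japan. J. Math. 2 (2007).
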